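\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}{Proposition}[subsection]
\newtheorem{Lemma}{Lemma}[subsection]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bC}{\mathbf C}
\newcommand{\bv}{\mathbf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
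\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\pR}{{}^p\mathrm R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Real loop Grassmannians with arbitrary coefficients]
{Perverse Sheaves on Real Loop Grassmannians\\ with Arbitrary Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the monoidal category of all spherical perverse sheaves on the loop Grassmannian of any real reductive group, with coefficients in any commutative Noetherian ring of finite global dimension. It is a category of modules given by explicit generators and relations, which are read off from the restricted root system. No prime is inverted. We deduce that Nadler's equivalence, between specialized sheaves and representations of a reductive subgroup $\check H$ of the dual group, holds over every such ring. In characteristic two, a second reductive group accounts for all of the simple objects.
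\end{abstract}

\maketitle

\section{Introduction}

One of the strengths of the geometric Satake equivalence is its indifference to coefficients. Let $G$ be a connected reductive complex algebraic group, and let $\kk$ be a commutative Noetherian ring of finite global dimension. Mirkovi\'c and Vilonen \cite{MV} proved that spherical perverse sheaves of $\kk$-modules on the loop Grassmannian of $G$ form a tensor category equivalent to $\Rep(\check G_\kk)$, the category of representations of the split dual group on finitely generated $\kk$-modules.

For a real form $G_\R$, Nadler constructed a perverse specialization functor $\pR$ from this category to perverse sheaves on the real loop Grassmannian $\Gr_\R$. His main theorem \cite[Theorem 1.2.2]{Nad} identifies the category $\bQ$ of subquotients of specialized sheaves with $\Rep(\check H)$, for a reductive subgroup $\check H\subset\check G$. It is narrower than its complex counterpart in two respects. First, the coefficients are the complex numbers. Second, $\bQ$ is usually a small part of the category of all spherical perverse sheaves, which involves non-trivial local systems and non-split extensions. In this paper, we remove both restrictions at once, for every real form.

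The larger category has been studied with coefficients of characteristic zero. Chen and Nadler \cite{CN} related it to loop spaces of symmetric varieties, and predicted that it is governed by a quantum supergroup at a root of unity. Macerato and Taylor \cite{MT}, following a suggestion of Dhillon and Wang, identified a block for $\mathrm{PGL}_2(\R)$ with the principal block of quantum $\mathrm{SL}_2$ at a fourth root of unity. Several semisimple cases are described in \cite{CMNO,CO,CY}, and the groups $\mathrm U(p,q)$ in \cite{CDMN}. As for other coefficients, Knop and Schalke \cite{KnS} construct combinatorially a homomorphism over $\Z$ from the dual group of a spherical variety to $\check G$, and Hone \cite{Hon} announces an approach to $\Gr_\R$ through sheaves modulo two. We know of no earlier description of either category with integral or modular coefficients.

We first describe the algebra which replaces $\check H$, then state the results and outline the geometry behind them.

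\subsection{The associated algebra}\label{ssalg}

Fix a maximal split torus $S_\R$ inside a maximal torus $T_\R$, and a minimal parabolic subgroup containing them. Let $\Lambda\subset\Lambda_T$ be the coweight lattices of the two tori. Let $\theta$ be the involution of $\Lambda_T$ given by conjugation, and put
$$\sigma=1+\theta,\qquad A=\Lambda/\sigma(\Lambda_T).$$
The elementary abelian $2$-group $A$ is the component group of the minimal parabolic. Let $a_i$, $i\in I$, be the simple restricted roots, let $\beta_i\in\Lambda$ be their coroots, and let $\rho$ be half the sum of the positive restricted roots, counted with multiplicity. Put
$$m_i=\dim\fg_{a_i}+2\dim\fg_{2a_i}=\la\rho,\beta_i\ra.$$
Weights will lie in $X=\Lambda\times\Z$, where the second factor records cohomological degree. When $A$ acts diagonalizably, they lie in $\Gamma=X\times\Hom(A,\pm1)$. Define a bicharacter of $\Gamma$ by
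$$b\big((\lambda,r,\chi),(\lambda',r',\chi')\big)=(-1)^{rr'}\chi'(\lambda).$$

Fix $i$, and omit it from the notation. Table~\ref{tab} assigns to it a set $J$ and an integer $\epsilon$. For $j\in J$, define $\gamma_j\in\Gamma$ and a sign $s_j$ by
$$\gamma_1=\big(\beta,m,(-1)^{\la a,\cdot\ra}\big),\quad s_1=1,\qquad\gamma_2=(\beta,m,1),\quad s_2=-1.$$
On a $\Gamma$-graded $\Q$-vector space, let $a$, $K_j$, $K'_j$ act in weight $\gamma=(\lambda,r,\chi)$ by the scalars $\la a,\lambda\ra$, $b(\gamma,\gamma_j)$, $b(\gamma_j,\gamma)$. Put
$$H_j=\tfrac12(K_j'-K_j),\qquad \bar H_j=\tfrac12(K_j'+K_j).$$
We consider operators $e,f$ of weights $\pm\epsilon(\beta,m,1)$, and $E_j,F_j$ of weights $\pm\gamma_j$, such that for all $j,k\in J$,
\begin{gather}
E_jE_k+E_kE_j=F_jF_k+F_kF_j=[e,E_j]=[f,F_j]=0,\label{r1}\\
[E_j,F_k]=\delta_{jk}H_j,\label{r2}\\
[e,F_j]=-s_jE_j\bar H_j,\qquad[f,E_j]=-s_jF_j\bar H_j,\label{r3}\\
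[e,f]=a/\epsilon-\tfrac12\textstyle\sum_j(E_jF_j+F_jE_j)H_j.\label{r4}
\end{gather}
They act on tensor products by
\begin{equation}\label{cop}
\begin{aligned}
\Delta E_j&=E_j\otimes K_j+1\otimes E_j,&\Delta e&=e\otimes1+1\otimes e+\textstyle\sum_js_jE_j\otimes E_jK_j,\\
\Delta F_j&=F_j\otimes1+K'_j\otimes F_j,&\Delta f&=f\otimes1+1\otimes f+\textstyle\sum_js_jF_jK'_j\otimes F_j.
\end{aligned}
\end{equation}

\begin{table}[h]
$$\begin{array}{|l|c|c|l|}\hline
m&J&\epsilon&\text{basis of }U^+_{i,n},\ n>0\\ \hline
\text{even}&\emptyset&1&e^{(n)}\\ \hline
\text{odd},\ \ge3&\{1\}&2&e^{(l)}\ \text{ if }n=2l\\
&&&e^{(l)}E_1\ \text{ if }n=2l+1\\ \hline
1&\{1,2\}&2&e^{(l)}\pm e^{(l-1)}E_1E_2\ \text{ if }n=2l\\
&&&e^{(l)}(E_1\pm E_2)\ \text{ if }n=2l+1\\ \hline
\end{array}$$
\caption{The three types of simple root. Here $e^{(l)}=e^l/l!$.}\label{tab}
\end{table}

Let $\mathbf U_i$ be the $\Q$-algebra, with orthogonal idempotents $1_\gamma$ in place of a unit, whose unital modules are the graded spaces with such operators. For $\nu\in X$ and $\tau\in A$, write $\tau1_\nu=\sum_\chi\chi(\tau)1_{(\nu,\chi)}$. Let $U_i^+=\bigoplus_{n\ge0}U^+_{i,n}$ be the $\Z$-span of $1$ and the elements in Table~\ref{tab}. Define $U_i^-$ in the same way from $f$ and the $F_j$. Let $\dot U_i\subset\mathbf U_i$ be the subring generated by the elements $u\tau1_\nu$ with $u\in U_i^\pm$. When $m=1$, none of $E_1,E_2,e$ lies in $U_i^+$. This is what makes the prime two special.

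Finally, define a category $\bC(\kk)$. An object is a finitely generated $X$-graded $\kk[A]$-module, with a $\kk$-linear action of each $\dot U_i$ that induces the grading and the action of $A$, such that
\begin{equation}\label{r5}
U_i^+\text{ commutes with }U_{i'}^-\text{ whenever }i\ne i'.
\end{equation}
No Serre relations are imposed.

\subsection{Sketch of geometry}

For $z\in\frac12\Z$, consider the components of $\Gr_\R$ whose $G_\R(\R[[t]])$-orbits have dimension congruent to $2z$ modulo $2$. Let $\bP^z(\kk)$ be the category of equivariant constructible complexes on these components, supported on finitely many orbits, with the following property. On an orbit of dimension $n$, the $*$-restriction lies in degrees $\le z-n/2$, and the $!$-restriction in degrees $\ge z-n/2$. Thus $\bP^0(\C)$ is Nadler's category of all spherical perverse sheaves. The direct sum
$$\bP(\kk)=\textstyle\bigoplus_z\bP^z(\kk)$$
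also includes their shifts and the odd components. Its product $\odot$ is the top perverse cohomology of convolution. Nadler's weight functors add up to a character functor $\Ch$ from $\bP(\kk)$ to $X$-graded $\kk[A]$-modules.

\begin{Theorem}\label{tmain}
For every real form and every $\kk$, the formulas \eqref{cop} make $\bC(\kk)$ a monoidal category, and $\Ch$ lifts to a monoidal equivalence
$$\bP(\kk)\simeq\bC(\kk).$$
The summand $\bP^z(\kk)$ corresponds to the modules whose weights have the form $(\lambda,\la\rho,\lambda\ra+z)$.

Let $\dot U$ and $U^\pm$ be the rings of operators on the objects of $\bC(\Q)$ generated by the $\dot U_i$ and $\tau1_\nu$, and by the $U_i^\pm$, respectively. Then $U^\pm$ are free over $\Z$, we have $\dot U=\bigoplus_\nu U^-\otimes U^+\otimes\Z[A]1_\nu$, and $\bC(\kk)$ is the category of unital $\dot U\otimes\kk$-modules that are finitely generated over $\kk$.
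\end{Theorem}

Let $\bQ(\kk)\subset\bP^0(\kk)$ consist of the subquotients of perverse specializations, with the perverse degree forgotten. Let $\check H$ be the split reductive group scheme over $\Z$ with weight lattice $\sigma(\Lambda_T)$, simple roots $\epsilon_i\beta_i$, and simple coroots $a_i/\epsilon_i$. For $\kk=\C$, the following is Nadler's theorem.

\begin{Theorem}\label{tnadler}
There is a closed embedding $\check H\subset\check G$ of group schemes over $\Z$, and for every $\kk$ an equivalence of tensor categories
$$\bQ(\kk)\simeq\Rep(\check H_\kk).$$
It takes $\Ch$ to the forgetful functor, and perverse specialization to restriction from $\check G_\kk$.
\end{Theorem}

As in \cite{Nad}, the commutativity constraint here is the one for which $\Ch$ is symmetric.

Let $\check G'$ be the split reductive group scheme with weight lattice $\{\lambda\in\Lambda\mid\la\rho,\lambda\ra\in\Z\}$, simple roots $\beta_i$, and simple coroots $a_i$. For a split real form, it is the quotient of $\check G$ by a central subgroup of order at most two.

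\begin{Theorem}\label{ttwo}
\textup{(a)} If every $m_i$ is even, then $\bP^0(\kk)\simeq\Rep(\check G'_\kk\times A)$ as monoidal categories, for every $\kk$.

\textup{(b)} For any real form and any field $\kk$ of characteristic two, $\Rep(\check G'_\kk)$ is a full monoidal subcategory of $\bP^0(\kk)$. It is closed under subquotients and contains every simple object. The weight multiplicities of $\mathrm{IC}^\lambda$ are those of the simple $\check G'_\kk$-module of highest weight $\lambda$.
\end{Theorem}

The proof of Theorem~\ref{tmain} uses neither the Decomposition Theorem nor parity vanishing. Its starting point is that each weight functor is represented, on sheaves of bounded support, by a product of two standard objects. In real rank one, we compute the fusion of real cycles by the Chinese remainder theorem, and this yields the operators, their relations, and the lattices of Table~\ref{tab}. In higher rank, a dimension estimate drawn from the complex equivalence shows that these operators generate over $\Z$. Finally, a relation that holds rationally is shown to hold on every finite module, which rules out torsion.

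Several of the ideas have precedents. Generating modules by a highest vector tensored with a lowest vector is Lusztig's method \cite[Chapter 23]{Lus}. Approximating semi-infinite orbits by translates of large spherical orbits is the method of \cite{Gai}. One-sided fusion was used for $\mathrm{PGL}_2(\R)$ in \cite{MT}, and multiplication by fusion of cycles appears in the complex case in \cite{BKK}. That finiteness forces the Serre relations is classical for Lie algebras; see \cite{Fie} for divided power operators without Serre relations. We do not address the derived category or the braiding, which are also part of the prediction in \cite{CN}.

\subsection{Organization of paper}

Section~\ref{sprel} fixes notation and recalls hyperbolic localization. Section~\ref{schar} treats the character functor and the standard objects. Section~\ref{sone} contains the calculation in real rank one. Theorem~\ref{tmain} is proved in Section~\ref{sgen}, and the other two theorems in Section~\ref{ssub}.

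\section{Preliminaries}\label{sprel}

\subsection{Notation}\label{ssnot}

From now on, groups and loop Grassmannians on the geometric side are real unless they carry the subscript $\C$. Put $\cO=\R[[t]]$ and $\cK=\R((t))$. Let $P=MN$ be the minimal parabolic, $N^-$ the opposite of $N$, and $P_i=L_iN_i$ the standard parabolic attached to $a_i$. If $I$ is empty, then $\Gr=\Lambda$ and Theorem~\ref{tmain} is immediate, so we exclude this case until Section~\ref{ssub}.

The map $\lambda\mapsto\lambda(-1)$ identifies $A$ with $\pi_0(T)=\pi_0(M)$, which surjects onto the component group of every standard Levi subgroup. If $2a_i$ is a root, then $\dim\fg_{a_i}$ is even and $\beta_i\in2\Lambda$. Otherwise, the flag manifold of $L_i$ is a sphere of dimension $m_i$. The boundary map from its fundamental group to $A$ takes the circle $\R\mathbb P^1$ coming from $\mathrm{SL}_2(\R)$ to the class of $\beta_i$. Hence
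\begin{equation}\label{ebeta}
\beta_i\in\sigma(\Lambda_T)\quad\text{if }m_i>1.
\end{equation}
When $m_i$ is odd, $(-1)^{\la a_i,\cdot\ra}$ is the orientation character of $M$ on $\fg_{a_i}$, so it is a character of $A$. These remarks show that $\gamma_1$ and the root datum of $\check H$ are well defined.

For $\lambda\in\Lambda$, put $\Gr^\lambda=G(\cO)t^\lambda$, $S^\lambda=N(\cK)t^\lambda$, and $T^\lambda=N^-(\cK)t^\lambda$. We use the following facts from \cite[Sections 3.6, 8.2, 8.5]{Nad}. These sets are the intersections of $\Gr$ with the corresponding complex orbits. For $\lambda$ dominant, $\Gr^\lambda$ has dimension $2\la\rho,\lambda\ra$ and is a vector bundle over a real flag manifold. The sets $S^\nu$ and $T^\nu$ meet it only if $t^\nu\in\overline{\Gr}{}^\lambda$, and
\begin{equation}\label{edim}
\dim(S^\nu\cap\Gr^\lambda)\le\la\rho,\lambda+\nu\ra,\qquad\dim(T^\nu\cap\Gr^\lambda)\le\la\rho,\lambda-\nu\ra.
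\end{equation}
For $\lambda$ dominant, $T^\lambda$ meets $\overline{\Gr}{}^\lambda$ in the point $t^\lambda$, and $S^\lambda$ meets it in the open cell $N(\cO)t^\lambda$. For $\lambda$ antidominant, the roles of $N$ and $N^-$ are exchanged. For $\lambda$ regular, the stabilizer of $t^\lambda$ in $G(\cO)$ contains $M$ and has component group $A$. For complexes constructible along the orbits, equivariance for $G$ and for $G(\cO)$ are the same.

\subsection{Hyperbolic localization}

Let $\R_{>0}$ act by diagonal matrices on a real projective space, and trivially on a semi-algebraic parameter space. For a fixed component of the product, let $s,t$ be the inclusions of its attracting and repelling sets, and let $p,q$ be their limit maps.

\begin{Lemma}\label{lhyp}
For a bounded complex $\cF$ of $\kk$-modules which is constant along orbits, the natural map $q_*t^!\cF\to p_!s^*\cF$ is an isomorphism.
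\end{Lemma}

This is the result of Goresky and MacPherson \cite[Proposition 9.2]{GM}, in the form used in \cite[Proposition 8.7.1]{Nad}. We include a proof to confirm that the coefficients play no role.

\begin{proof}
By the contraction principle \cite[Proposition 3.7.5]{KS}, $q_*$ and $p_!$ are the $*$- and $!$-restrictions to the fixed set. The map is induced by $\cF\to s_*s^*\cF$. Work in a linear chart, and push forward along homogeneous norms in the attracting and repelling directions. This map is proper. It reduces us, with parameters, to the quadrant $u,v\ge0$ with the action $(u/r,rv)$.

Every complex there is an extension of complexes of three kinds. For those supported on $v=0$, the assertion is trivial. For those extended by zero from the ray $u=0<v$, both sides vanish. One that vanishes on both axes is pulled back along $uv$. This function is a trivial fibration with contractible fibers, both on the quadrant and on its subset $u>0$. Thus both sides vanish again.
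\end{proof}

\section{Character functors}\label{schar}

\subsection{Weight functors}\label{sswt}

For an equivariant complex $\cF$, put
$$\Ch(\cF)_{(\nu,r)}=H^r_c(S^\nu,\cF)\simeq H^r_{T^\nu}(\Gr,\cF).$$
The group $M$ acts through $A$. We omit $r$ when it is understood.

Let $\cF\in\bP^z(\kk)$. As in \cite[Theorem 8.5.1]{Nad}, the two estimates \eqref{edim} bound $r$ from above and from below, and only $r=z+\la\rho,\nu\ra$ survives. Hence $\Ch$ is exact on $\bP(\kk)$, and the character of any complex is the sum of the characters of its perverse cohomology sheaves. If $\Gr^\lambda$ is open in the support of $\cF$, then the dominant and antidominant conjugates of $\lambda$ are both weights. Hence $\Ch$ is faithful and detects perverse degrees.

Let $\Ch_i$ be hyperbolic localization to $\Gr_{L_i}$ along $P_i$. By base change it preserves characters. It is therefore an exact functor from $\bP(\kk)$ to the corresponding category for $L_i$. Similarly, we have a functor $\bP(\Z)\to\bP(\kk)$ given by the top perverse cohomology of $\kk\otimes^L-$. On characters it is $\kk\otimes-$.

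\subsection{Monoidal structure}

\begin{Lemma}\label{lfus}
\textup{(a)} Convolution is right $t$-exact. The functors $\Ch$ and $\Ch_i$ are monoidal for $\odot$, compatibly with each other and with extension of scalars.

\textup{(b)} For $\eta,\nu\in\Lambda$, the submodule
$$\textstyle\bigoplus_{\nu_1\ge\eta}\Ch(\cF)_{\nu_1}\otimes\Ch(\cG)_{\nu-\nu_1}\subset\Ch(\cF\odot\cG)_\nu$$
is the image of the local cohomology of $\cF\tilde\boxtimes\cG$ along $\bigcup_{\nu_1\ge\eta}T^{\nu_1}\tilde\times T^{\nu-\nu_1}$.

\textup{(c)} There is an isomorphism $\cF\odot\cG\simeq\cG\odot\cF$ which carries each of these submodules onto $\bigoplus_{\nu_1\ge\eta}\Ch(\cG)_{\nu-\nu_1}\otimes\Ch(\cF)_{\nu_1}$.
\end{Lemma}

\begin{proof}
We use the real global convolution diagram of \cite[Section 6.3]{Nad}, with $n$ factors, over the real line. The twisted product of complexes $\cF_1,\dots,\cF_n$ is locally pulled back from a fiber over $\R^n$. Let $\jmath$ be the inclusion of the chamber $z_1>\dots>z_n$ into its closure. Over the closure, the twisted product is therefore $\jmath_*(\cF_1\boxtimes\dots\boxtimes\cF_n)$. The same is true of its proper direct image on the Beilinson-Drinfeld Grassmannian, whose fiber at the origin is the convolution.

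By Lemma~\ref{lhyp}, hyperbolic localization has two descriptions. One commutes with $\jmath_*$, and the other with restriction and external products. Taking $n=2$ gives the monoidal structures on the derived level, and taking $n=3$ gives their associativity. They are compatible because they are so over the open chamber. The K\"unneth formula now gives (a).

Next apply Lemma~\ref{lhyp} on the convolution space itself. For the same reasons, the relative local cohomology along $T^{\nu_1}\tilde\times T^{\nu_2}$ is a constant complex on $\R^2$, and it commutes with restriction to fibers. The same then holds for the unions in (b). Assertion (b) is clear off the diagonal, so it holds on the diagonal.

This argument applies equally to the identification of $\Ch(\cF\odot\cG)$ with a tensor product given by the chamber $z_1<z_2$. Over the closure of that chamber, the fused sheaf is the one which defines the monoidal structure for the pair $(\cG,\cF)$. This gives (c).
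\end{proof}

\subsection{Standard objects}

Call $x=(\lambda,r)\in X$ \emph{positive} if $\lambda$ is regular dominant, and \emph{negative} if $\lambda$ is regular antidominant. We say that it is \emph{deep} if all of the numbers $|\la a_i,\lambda\ra|$ are sufficiently large.

Let $x$ be positive or negative, and let $B$ be an $A$-module which is free of finite rank over $\kk$. There is a unique shifted equivariant local system $\cL$ on $\Gr^\lambda$ whose extension by zero $\cL_!$ has $\Ch(\cL_!)_x=B$. Let $W_x(B)$ be the top perverse cohomology of $\cL_!$. We use the same symbol for its character. Then
\begin{equation}\label{estd}
W_x(B)_\nu=H_c^{\mathrm{top}}(S^\nu\cap\Gr^\lambda,\cL),
\end{equation}
where the top degree refers to the bound in \eqref{edim}. These objects commute with extension of scalars. When $B$ is $\kk[A]$, or $\kk$ with the action of a character, we write $v_x$ for the element $1\in B$.

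For $x,x'$ both positive or both negative, adjunction gives a unique morphism
\begin{equation}\label{ecomult}
W_{x+x'}(B\otimes B')\to W_x(B)\odot W_{x'}(B')
\end{equation}
which is the identity in weight $x+x'$.

\begin{Proposition}\label{prep}
Fix $\nu\in X$ and a closed finite union of orbits $Z$. Let $x$ be positive and deep, and put $y=\nu-x$. Then for all $\cF\in\bP(\kk)$ supported on $Z$, restriction to the product of the extreme weight spaces is an isomorphism
$$\Hom(W_x(B)\odot W_y(B'),\cF)\simeq\Hom_A(B\otimes B',\Ch(\cF)_\nu).$$
\end{Proposition}

\begin{proof}
Let $\lambda,\mu$ be the coweights of $x,y$. Only finitely many $T^{\eta}$ meet $Z$, each in a set of finite type. So for deep $x$, we have $T^\eta\cap Z\subset t^\lambda N^-(\cO)t^{\eta-\lambda}$ with $\eta-\lambda$ antidominant. It follows that
\begin{equation}\label{eapprox}
t^\lambda\Gr^\mu\cap Z=T^{\lambda+\mu}\cap Z\subset t^\lambda N^-(\cO)t^\mu.
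\end{equation}

By right $t$-exactness and adjunction, the group of morphisms in question is $\Hom(\cL\tilde\boxtimes\cL',\mathrm{mult}^!\cF)$, taken equivariantly on $\Gr^\lambda\tilde\times\Gr^\mu$. This space is induced from its fiber $t^\lambda\Gr^\mu$ over $t^\lambda$. Taking $!$-restriction to the fiber, we obtain the group of morphisms from $B\otimes\cL'$, suitably shifted, to the $!$-restriction of $\cF$, equivariant for the stabilizer of $t^\lambda$.

By \eqref{eapprox}, the target is supported in a cell on which $\cL'$ is constant. Thus the non-equivariant complex of morphisms is $\Hom(B\otimes B',\Ch(\cF)_\nu)$, concentrated in degree zero. The equivariant morphisms are therefore its $A$-invariants. This isomorphism is evaluation on the local cohomology along $\{t^\lambda\}\tilde\times T^\mu$. By Lemma~\ref{lfus}(b), it is the asserted map.
\end{proof}

Put
$$\cP_{x,y}=W_x(\kk)\odot W_y(\kk[A]),\qquad\bv=v_x\otimes v_y.$$
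By the proposition, every weight vector of every object is the image of some $\bv$. The proposition also gives, for deep positive $x$, a \emph{pairing} $W_x(\kk)\odot W_{-x}(\kk)\to\mathbf 1$ taking $v_x\otimes v_{-x}$ to $1$, and similarly for rank one coefficients twisted by a character.

\begin{Lemma}\label{lface}
The part of $\Ch_i(W_x(B))$ on the component of $\Gr_{L_i}$ containing $t^\lambda$ is the standard object $W_x(B)$ of $L_i$.
\end{Lemma}

\begin{proof}
It suffices to show that the points of $\Gr^\lambda$ attracted to this component lie in $P_i(\cO)t^\lambda$, since this set is a bundle of Euclidean spaces over $\Gr_{L_i}^\lambda$.

Take a highest weight vector $v$, of weight $\omega$, in an irreducible representation, such that its line has stabilizer $P_i$. If $g\in G(\cO)$ and $gt^\lambda$ is attracted to the component, then $t^{-\lambda}g^{-1}v$ has valuation $-\la\omega,\lambda\ra$. This forces the coefficient of $v$ in $g^{-1}v$ to be a unit. Indeed, for $x$ positive the other weights contribute larger valuations, and for $x$ negative the other coefficients must all be non-units. Hence $g=g'n$ with $g'\in P_i(\cO)$ and $n\in N_i^-(\cO)$. The condition now says that $t^{-\lambda}n^{-1}t^\lambda v$ is integral. The orbit map of $N_i^-$ at $v$ is a closed embedding, so $t^{-\lambda}nt^\lambda\in N_i^-(\cO)$. Thus $gt^\lambda=g't^\lambda$ in $\Gr$.
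\end{proof}

\section{Real rank one}\label{sone}

In this section $I$ has one element, which we omit from the notation. The center of $G$ is arbitrary. Until Section~\ref{ssint} the coefficients are $\Q$, so that characters are graded by $\Gamma$. For $(x,\chi)\in\Gamma$, we write $W_{(x,\chi)}=W_x(\chi)$. A covector is given the weight of the vectors with which it pairs.

\subsection{Fusion of cycles}

The transposes of \eqref{ecomult} make
$$\cA=\bigoplus_{y\in\Gamma\text{ negative}}W_y^*,\qquad\cA'=\bigoplus_{x\in\Gamma\text{ positive}}W_x^*$$
into algebras. We compute them.

Let $\Phi$ be the ring of locally constant integer-valued functions on $\mathfrak n^-\setminus\{0\}$. It is $\Z$ unless $m=1$. Let $\cR_0=\Phi[p^{\pm1}]$ be the skew Laurent ring with $p\,\phi(Y)=\phi(-Y)\,p$, and put
$$\cN^\pm=\Z\oplus\textstyle\bigoplus_{n>0}\Phi p^{\pm n},\qquad w=p^\epsilon,\qquad p_1=p,\qquad p_2=\sgn\cdot p.$$
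Here $p_j$ is used only for $j\in J$. The element $w$ is central, $p_j^2=s_jw$, and $p_1p_2=-p_2p_1$. Give $w$ and $p_j$ the weights of $e$ and $E_j$.

Form two crossed products $\cR$ and $\cR'$ of $\cR_0\otimes\Q$ with $\Gamma$. They are obtained by adjoining elements $c_\gamma$, respectively $c'_\gamma$, which are multiplicative in $\gamma$, commute with $w$, and satisfy
$$c_\gamma p_j=K_j(\gamma)p_jc_\gamma,\qquad c'_\gamma p_j=K'_j(\gamma)p_jc'_\gamma.$$

Note that $b(\gamma_j,\gamma_k)=-1$ for all $j,k$. For a positive or negative weight $\gamma=(\lambda,r,\chi)$, put $d=|\la a,\lambda\ra|$ and $\kappa_j=H_j(\gamma)^2\in\{0,1\}$. Then
$$(-1)^{\kappa_1}=(-1)^d\chi(\beta),\qquad(-1)^{\kappa_2}=\chi(\beta).$$
In view of \eqref{ebeta}, there is an integer $h\ge0$ with $d=\epsilon h+\sum_j\kappa_j$.

\begin{Proposition}\label{pcyc}
There are weight-preserving embeddings of algebras $\cA\subset\cR$ and $\cA'\subset\cR'$ under which
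\begin{align*}
W_y^*&\ \text{ is spanned by }\ c_y,\quad\Phi p^nc_y\ \ (0<n<d),\quad w^h\textstyle\prod_jp_j^{\kappa_j}c_y,\\
W_x^*&\ \text{ is spanned by }\ c'_x,\quad\Phi p^{-n}c'_x\ \ (0<n<d),\quad w^{-h}\textstyle\prod_jp_j^{-\kappa_j}c'_x.
\end{align*}
Here $c_y,c'_x$ are dual to $v_y,v_x$. Over $\Z$, the characters of the standard objects are free, and the dual lattices are the integral spans of these lists.
\end{Proposition}

\begin{proof}
\emph{Cycles.} Let $y=(\mu,r,\chi)$. The orbit $\Gr^\mu$ is a vector bundle over the sphere $G/P$. It is the union of the two open cells $N^-(\cO)t^\mu$ and $S^{\mu+d\beta}\cap\Gr^\mu$. Write a point of the first as $t^\mu\exp(Y_1+Y_2)$, with $Y_k\in\fg_{-ka}\otimes\cK$.

For real $Y_k$, the formula for the Iwasawa projection \cite[Chapter IX, Theorem 3.8]{Hel} says that $\exp(Y_1+Y_2)$ multiplies the squared length of a highest vector of weight $la$ by
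$$\big((1+c|Y_1|^2)^2+4c|Y_2|^2\big)^l,$$
for a constant $c>0$. This polynomial identity persists over $\cK$. Taking valuations, we find that our point lies in $S^{\mu+n\beta}$, where
$$n=\max(0,-\val Y_1,-\tfrac12\val Y_2).$$

The points for which this maximum is at most a given $n\le d$ form a Euclidean space. If $n$ is not an integer, its dimension is less than the top degree $mn$, so it contributes nothing to \eqref{estd}. If $n$ is an integer, its dimension is $mn$. We orient it by fixing orientations of the root spaces and listing coefficients by increasing powers of $t$. For $n>0$, the maximum equals $n$ exactly when the leading coefficient $Y\in\mathfrak n^-$, formed from the coefficients of $t^{-n}$ in $Y_1$ and of $t^{-2n}$ in $Y_2$, is non-zero.

Trivialize $\cL$ on the first cell by its stalk at $t^\mu$. Let $\phi p^nc_y$ denote integration over this oriented set against $\phi(Y)$. Its weight is as asserted. For $n<d$, this describes all covectors.

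For $n=d$, the intersection is the second cell. There is one generating covector, which we record by its restriction to the first cell. If $m>1$, the overlap is connected, and the restriction is $\pm p^dc_y$. If $m=1$, the signs on the two halves of the overlap differ by the monodromy around $\R\mathbb P^1$ of $\cL$ tensored with the orientation sheaf. This is $\chi(\beta)$, since $\beta(-1)$ acts trivially on the tangent space. Thus a factor $\sgn$ appears exactly when $\kappa_2=1$. This gives the first list, and shows that the groups \eqref{estd} are free over $\Z$.

\emph{Products.} Take two weights $y_1,y_2$, and points $z_1\ge z_2$. The first cells fuse to an open family of cells $N^-[z](z-z_1)^{\mu_1}(z-z_2)^{\mu_2}$, on which the fused sheaf is constant. Under factorization, the product of the Euclidean spaces indexed by $n_1$ and $n_2$ is the orbit of the base point under
$$\exp(g\,\fg_{-a}[z]+g^2\fg_{-2a}[z]),\qquad g=(z-z_1)^{d_1-n_1}(z-z_2)^{d_2-n_2}.$$
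These orbits form a smooth family, whose fiber at $z_1=z_2$ is the space indexed by $n_1+n_2$. By the construction in Lemma~\ref{lfus}, the product of two covectors is the limit of their product cycle in this family. It remains to follow orientations and coefficients.

A line in $\fg_{-a}$ contributes to the tangent space the polynomials $gq$ with $\deg q<n_1+n_2$. Factorization reduces $gq$ modulo $(z-z_1)^{d_1}$ and modulo $(z-z_2)^{d_2}$. In the bases of increasing powers, its determinant is
$$(z_2-z_1)^{n_1n_2}(z_1-z_2)^{(d_2-n_2)n_1}(z_2-z_1)^{(d_1-n_1)n_2},$$
which has sign $(-1)^{d_1n_2}$. For a line in $\fg_{-2a}$, all of the $d$'s and $n$'s are doubled, and the sign is positive. The K\"unneth formula contributes $(-1)^{r_1mn_2}$, from moving the shift of $\cL_1$ past the second cycle. When $m=1$, the two leading coefficients are $(z_1-z_2)^{d_2-n_2}q(z_1)$ and $(z_2-z_1)^{d_1-n_1}q(z_2)$. Therefore
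\begin{multline*}
(\phi_1p^{n_1}c_{y_1})(\phi_2p^{n_2}c_{y_2})\\
=(-1)^{m(d_1+r_1)n_2}\,\phi_1(Y)\,\phi_2((-1)^{d_1-n_1}Y)\,p^{n_1+n_2}c_{y_1+y_2}.
\end{multline*}
This is the product of $\cR$.

\emph{The second algebra.} Let $x$ be the highest weight of $W_y$. It has the same $d$ and $\kappa_j$ as $y$. Identify $W_x$ with $W_y$ so that $c'_x=w^h\prod_jp_j^{\kappa_j}c_y$. This element commutes with $p_j$ up to the sign
$$K_j(y)(-1)^{\sum_{k\ne j}\kappa_k}=K'_j(y)(-1)^{\sum_k\kappa_k}=K'_j(x).$$
By the uniqueness in \eqref{ecomult}, the products of $\cA'$ and $\cA$ differ on each pair of summands only by the scalar that makes the $c'_x$ multiplicative. The second description follows.
\end{proof}

There is now a symmetry, which reverses all products and exchanges
$$(y,p_j,w,c,K_j,E_j,e,a)\longleftrightarrow(x,p_j^{-1},w^{-1},c',K'_j,F_j,f,-a).$$
It preserves the proposition and the formulas \eqref{r1}--\eqref{cop}. We use it to halve the arguments.

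\subsection{Construction of the operators}\label{ssop}

Let $v\in\Ch(\cF)_\nu$. Choose a morphism $\varphi:W_x\odot W_y\to\cF$ taking $v_x\otimes v_y$ to $v$. Define $\Theta v\in\Ch(\cF)\otimes\cR$ and $\Theta'v\in\Ch(\cF)\otimes\cR'$ by
$$\la\xi,\Theta v\ra=c_x\cdot\xi(\varphi(v_x\otimes-)),\qquad\la\xi,\Theta'v\ra=\xi(\varphi(-\otimes v_y))\cdot c'_y,$$
for covectors $\xi$.

\begin{Lemma}\label{ltheta}
The maps $\Theta,\Theta'$ are well defined, linear, and natural in $\cF$. We have $\Theta(v\otimes v')=\Theta(v)\Theta(v')$, and the same for $\Theta'$.
\end{Lemma}

\begin{proof}
For $\eta$ positive and deep, compose $\varphi$ with the transition morphism
$$W_{x+\eta}\odot W_{y-\eta}\to W_x\odot W_\eta\odot W_{-\eta}\odot W_y\to W_x\odot W_y$$
built from \eqref{ecomult} and the pairing. This multiplies $\xi(\varphi(v_x\otimes-))$ on the left by $c_{-\eta}$, and so does not change $\Theta v$. By Proposition~\ref{prep}, any two choices agree after such replacements. This proves the first sentence.

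Composing with \eqref{ecomult} on one side only, we obtain
\begin{equation}\label{eside}
\Theta(v_x\otimes v)=(v_x\otimes c_x)\Theta(v),\qquad\Theta(v\otimes v_y)=\Theta(v)\Theta(v_y),
\end{equation}
where $\Theta v_x=v_x\otimes c_x$ and $\la\xi,\Theta v_y\ra=\xi$. By naturality, it suffices to prove multiplicativity for $v_x\otimes v_y$ and $v_{x'}\otimes v_{y'}$, with $x'$ deep. By \eqref{eside}, it suffices to prove it for $v_y$ and $v_{x'}$.

Now $\Theta$ preserves the subspace $v_{x'}\otimes W_y$. By Lemma~\ref{lfus}(c), it also preserves $W_y\otimes v_{x'}$. So we may write $\Theta(v_y\otimes v_{x'})=\sum_k u_k\otimes v_{x'}\otimes\zeta_k$. Tensor on the right with $v_{-x'}$, use \eqref{eside}, and apply the pairing. The result is $\Theta v_y=\sum_ku_k\otimes\zeta_kc_{-x'}$, which is the required identity.

The argument for $\Theta'$ is symmetric, since the isomorphism of Lemma~\ref{lfus}(c) also carries $W_{x'}\otimes v_y$ onto $v_y\otimes W_{x'}$.
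\end{proof}

The monomials $w^l\prod_jp_j^{k_j}$, with $l\ge0$ and $k_j\in\{0,1\}$, form a basis of $\cN^+\otimes\Q$. Expand $\Theta v$ in $c_\nu$ times this basis. The constant term is $v$. Define $E_jv$ and $ev$ to be the coefficients of $c_\nu p_j$ and $c_\nu w$. Similarly, define $F_jv$ and $fv$ to be the coefficients of $p_j^{-1}c'_\nu$ and $w^{-1}c'_\nu$ in $\Theta'v$. Comparing coefficients in Lemma~\ref{ltheta} gives exactly \eqref{cop}.

The transposes of these operators satisfy the Leibniz rules dual to \eqref{cop}. In particular, $E_j^t$ and $e^t$ commute with left multiplication by the $c_y$, so they extend to $\bigoplus_\gamma c_\gamma\cN^+\otimes\Q$. There they are determined by their values on generators. The same applies to $F_j^t$ and $f^t$. We find that $e^t$ and $f^t$ differentiate the basic monomials with respect to $w$ and $w^{-1}$, and that for $\xi$ of weight $\gamma$,
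\begin{equation}\label{etrans}
E_j^t\xi=\tfrac12\big(\xi p_j^{-1}-K_j(\gamma)p_j^{-1}\xi\big),\qquad F_j^t\xi=\tfrac12\big(p_j\xi-K'_j(\gamma)\xi p_j\big).
\end{equation}
The second formula may be read in either $\cR'$ or $\cR$, because our identification of $W_x^*$ with $W_y^*$ comes from an isomorphism of $\cR_0$-bimodules.

\subsection{Relations}

\begin{Proposition}\label{prel}
The operators satisfy \eqref{r1}--\eqref{r4}. The coefficients of $\Theta$ and $\Theta'$ with respect to $\Z$-bases of $\cN^+$ and $\cN^-$ form $\Z$-bases of $U^+$ and $U^-$.
\end{Proposition}

\begin{proof}
Any polynomial $u$ in $e$ and the $E_j$ satisfies $u(v_x\otimes v_y)=v_x\otimes uv_y$, and so does any coefficient of $\Theta$. Such an operator is determined by its values on the vectors $v_y$. The formulas for the transposes therefore give \eqref{r1}. They also show that the operators $e^{(l)}\prod E_j^{k_j}$ are the coefficients of the basic monomials, up to a sign when both $E_1$ and $E_2$ occur.

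If $m=1$, then $\Phi p^n$ has the basis $\frac12(1\pm\sgn)p^n$. This is $\frac12w^l(p_1\pm p_2)$ for $n=2l+1$, and $\frac12w^{l-1}(w\pm p_2p_1)$ for $n=2l$. Its dual basis is the one in Table~\ref{tab}. For $m>1$, the basic monomials are already a basis of $\cN^+$. The case of $U^-$ is symmetric.

We take the remaining relations in order. Note that $K_j,K_j'$ are involutions which anticommute with $E_k,F_k$ and commute with $e,f$. Let $Z$ be either side of \eqref{r2}, of the first relation of \eqref{r3}, or of \eqref{r4}. Expanding by \eqref{cop}, and using the earlier relations, we find respectively
\begin{align*}
\Delta Z&=Z\otimes K_j+K'_k\otimes Z,\\
\Delta Z&=Z\otimes1+K_j'\otimes Z+s_j(H_j\otimes E_jK_j-E_jK'_j\otimes H_jK_j),\\
\Delta Z&=Z\otimes1+1\otimes Z+\textstyle\sum_j\big(E_jH_j^2\otimes F_j-E_j\otimes F_jH_j^2-(F_j\otimes E_j)\Delta H_j\big)\\
&\qquad-\textstyle\sum_j(E_jF_j\otimes E_jF_j-F_jE_j\otimes F_jE_j)(K'_j\otimes K_j),
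\end{align*}
where $\Delta H_j=H_j\otimes K_j+K'_j\otimes H_j$. Thus in each case the difference of the two sides is skew-primitive. To show that it kills $v_x\otimes v_y$, and hence everything, it suffices to show that it kills $v_x$ and $v_y$. By symmetry, it suffices to check all of the relations on $v_y$.

From Section~\ref{ssop} and the identity $c_y=\pm w^{-h}\prod p_j^{-\kappa_j}c'_x$, we obtain
\begin{gather*}
F_j^t(c_y)=-H_j(y)c_yp_j,\qquad f^t(c_y)=h\,c_yw,\\
F_j^t(c_yp_k)=\tfrac12c_y\big(K_j(y)p_jp_k+K'_j(y)p_kp_j\big).
\end{gather*}
Hence
$$F_kE_jv_y=-\delta_{jk}H_jv_y,\qquad F_jev_y=s_jE_j\bar H_jv_y,\qquad fev_y=hv_y.$$
Since $F_j$ and $f$ kill $v_y$, the first two identities give \eqref{r2} and the first relation of \eqref{r3}. Both sides of the second relation of \eqref{r3} kill $v_y$. Finally, the right side of \eqref{r4} acts on $v_y$ by $-d/\epsilon+\frac12\sum\kappa_j=-h$, as does the left side.
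\end{proof}

\subsection{Integral structure}\label{ssint}

We return to weights in $X$.

\begin{Proposition}\label{pint}
\textup{(a)} For every $\kk$, the ring $\dot U_i$ acts naturally on $\Ch$. Its coproduct is defined over $\Z$ and gives the action on $\cF\odot\cG$. For $u^\pm\in U^\pm$ and weight vectors $v,v'$,
\begin{equation}\label{etri}
\begin{aligned}
u^+(v\otimes v')&=v\otimes u^+v'+(\text{terms with first factor of higher weight}),\\
u^-(v\otimes v')&=u^-v\otimes v'+(\text{terms with second factor of lower weight}).
\end{aligned}
\end{equation}

\textup{(b)} The maps $U^-\to W_x(\Z)$ and $U^+\otimes\Z[A]\to W_y(\Z[A])$, given by acting on $v_x$ and $v_y$, are surjective. They are bijective in degrees $n<d$.

\textup{(c)} As $u^\pm$ run through bases of $U^\pm$, the elements $u^-u^+\tau1_\nu$ form a basis of $\dot U_i$, and so do the elements $u^+u^-\tau1_\nu$. In either basis, $[u^+,u^-]1_\nu$ involves only terms whose two degrees are smaller than those of $u^+$ and $u^-$. The action of $\dot U_i$ on the objects of $\bP(\Q)$ is faithful.
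\end{Proposition}

\begin{proof}
Conjugation by $c_{(\nu,\chi)}$ preserves $\cN^+$ and does not depend on $\chi$. Conjugation by $c'_{(\lambda,r,\chi)}$ multiplies $\Phi p^{-n}$ by $((-1)^{mr}\chi(\beta))^n$, which is the value of an element of $\pm A$. So Lemma~\ref{ltheta} and Proposition~\ref{prel} express the coproducts of elements of $U^\pm$ integrally, in the triangular form \eqref{etri}.

The same remarks and the formula $\la\xi,\Theta v_y\ra=\xi$ identify $U_n^+\otimes\Z[A]$ with the top compactly supported cohomology of $S^{\mu+n\beta}\cap N^-(\cO)t^\mu$, with coefficients in $\Z[A]$. Under this identification, the action on $v_y$ is extension by zero to \eqref{estd}. This proves (b) for $W_y$. For $W_x$, it follows in the same way from the dual lattice in Proposition~\ref{pcyc}, which is saturated in $\cN^-c'_x$.

In particular, $u^\pm\bv$ lies in the integral form of $\cP_{x,y}$. By Proposition~\ref{prep}, $\dot U_i$ then preserves $\Ch(\cF)$ whenever $\cF\in\bP(\Z)$ has torsion-free character. Thus it acts on $\cP_{x,y}$ over any $\kk$.

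For a general vector $v=\varphi(\bv)$ over $\kk$, put $uv=\varphi(u\bv)$. This is independent of choices, because the transition morphisms are defined over $\Z$. On $\cP_{x,y}$ it agrees with the action just defined, because integral vectors are represented by integral morphisms. Every object is a quotient of a sum of objects $\cP_{x,y}$, so all relations and coproduct formulas carry over. This proves (a).

By \eqref{r1}--\eqref{r4}, each of the two families in (c) spans $\mathbf U_i$ over $\Q$. By \eqref{etri}, both $u^-u^+\tau\bv$ and $u^+u^-\tau\bv$ equal $u^-v_x\otimes u^+\tau v_y$ plus terms of smaller degrees. By (b), for deep $x$, each family gives a $\Z$-basis of $\cP_{x,y}$ in any prescribed range of degrees. Since $\dot U_i\bv$ is integral, (c) follows.
\end{proof}

\section{The general case}\label{sgen}

\subsection{The functor}

Through $\Ch_i$, each $\dot U_i$ acts on $\Ch$, compatibly with \eqref{cop}. Let $u^+\in U_i^+$ and $u^-\in U_{i'}^-$, with $i\ne i'$. The weights of $W_y$ lie above $y$, those of $W_x$ lie below $x$, and $\beta_i,\beta_{i'}$ are linearly independent. Therefore the correction terms in \eqref{etri} vanish, and
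$$u^-u^+\bv=u^-v_x\otimes u^+v_y=u^+u^-\bv.$$
By Proposition~\ref{prep}, relation \eqref{r5} holds on every object. We obtain an exact faithful functor $\Ch:\bP(\kk)\to\bC(\kk)$.

Let $\tilde U$ be the ring generated by the $\dot U_i$, amalgamated along the elements $\tau1_\nu$, subject to \eqref{r5}. Let $\tilde U^\pm$ be the tensor algebra on the sum of the groups $U^\pm_{i,n}$, for $i\in I$ and $n>0$. We give $U^\pm_{i,n}$ height $n$. The formulas \eqref{etri} hold for all $u^\pm\in\tilde U^\pm$. By Proposition~\ref{pint}(c) and \eqref{r5}, elements of $\tilde U^+$ and $\tilde U^-$ commute up to terms of smaller heights. In particular,
\begin{equation}\label{espan}
\tilde U1_\nu=\tilde U^-\tilde U^+\Z[A]1_\nu=\tilde U^+\tilde U^-\Z[A]1_\nu.
\end{equation}

Let $I^\pm\subset\tilde U^\pm$ be the annihilator of the objects of $\bP(\Q)$, and put $\bar U^\pm=\tilde U^\pm/I^\pm$. In each height, this quotient is free of finite rank over $\Z$.

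\begin{Lemma}\label{lstab}
Fix a bound on the height. For deep $x$ and $y$, the maps $\bar U^-\otimes\Q[A]\to W_x(\Q[A])$ and $\bar U^+\otimes\Q[A]\to W_y(\Q[A])$ are injective up to this height.
\end{Lemma}

\begin{proof}
We treat the second map. Decompose under $A$, and for negative $y\in\Gamma$ let $\mathfrak a_y\subset\bar U^+\otimes\Q$ be the annihilator of $v_y$. Compose $W_{y'+y}\to W_{y'}\odot W_y$ with the lowest covector of $W_{y'}$. By \eqref{etri}, this takes $uv_{y'+y}$ to $uv_y$. Hence $\mathfrak a_{y'+y}\subset\mathfrak a_y$. An element of every $\mathfrak a_y$ kills every $\bv$, so it is zero. In bounded height these spaces are finite-dimensional, so they vanish for deep $y$.
\end{proof}

\subsection{A criterion}

Consider the following two assertions.
\begin{itemize}
\item[(G)] For $x$ positive and $y$ negative, $W_x(\Z)=\tilde U^-v_x$ and $W_y(\Z[A])=\tilde U^+\Z[A]v_y$.
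\item[(S)] For every $\kk$, the ideals $I^\pm$ annihilate every object of $\bC(\kk)$.
\end{itemize}

\begin{Proposition}\label{pcrit}
If \textup{(G)} and \textup{(S)} hold for $G$, then so does Theorem~\ref{tmain}.
\end{Proposition}

\begin{proof}
Extend all rings to $\kk$. Let $\mathfrak a^-\subset\tilde U^-$ and $\mathfrak a^+\subset\tilde U^+\otimes\kk[A]$ be the annihilators of $v_x\in W_x(\kk)$ and $v_y\in W_y(\kk[A])$. Both kill $\bv$. With $\nu=x+y$, we claim that
\begin{equation}\label{epres}
\tilde U1_\nu/(\tilde U\mathfrak a^-1_\nu+\tilde U\mathfrak a^+1_\nu)\longrightarrow\Ch(\cP_{x,y}),\qquad u\mapsto u\bv,
\end{equation}
is an isomorphism.

Filter the source by the total height of the terms $u^-u^+\tau$ in \eqref{espan}. Filter the target by the sum of the heights by which the two factors differ from $x$ and $y$. The associated graded of the source is a quotient of $\tilde U^-\otimes\tilde U^+\otimes\kk[A]$. The quotient map kills $\tilde U^-\otimes\mathfrak a^+$. It also kills $\mathfrak a^-\otimes\tilde U^+\otimes\kk[A]$, since $\mathfrak a^-$ is stable under $A$ and commutes with $\tilde U^+$ up to lower terms. So by (G), this associated graded is a quotient of $W_x(\kk)\otimes W_y(\kk[A])$. By \eqref{etri}, the composite map to the associated graded of the target is the identity. The claim follows.

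In particular, $\bv$ generates. Thus the submodule of $\Ch(\cF)$ generated by a weight vector is the character of the image of a morphism $\cP_{x,y}\to\cF$. Since $\kk$ is Noetherian, every submodule comes from a subobject. Applying this to graphs of homomorphisms shows that $\Ch$ is full.

By (G) and (S), we have surjections $\bar U^-\to W_x(\Z)$ and $\bar U^+\otimes\Z[A]\to W_y(\Z[A])$ over $\Z$. Their sources are free. By Lemma~\ref{lstab}, they are therefore bijective up to any prescribed height when $x$ and $y$ are deep. They remain so over $\kk$.

Now let $V\in\bC(\kk)$ and $v\in V_\nu$, and take $x$ deep. Elements of $\mathfrak a^\pm$ of large height kill $v$, because $V$ has finitely many weights. Those of small height lie in the span of $I^-$ or $I^+A$, so they kill $v$ by (S). By \eqref{epres}, $v$ is the image of $\bv$ under a homomorphism. Thus $V$ is a quotient of the character of a finite sum of objects $\cP_{x,y}$. The kernel comes from a subobject, so $\Ch$ is essentially surjective. The monoidal assertion follows from Proposition~\ref{pint}(a), and the description of $\bP^z(\kk)$ from Section~\ref{sswt}.

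Finally, the equivalence over $\Q$ gives $\bar U^\pm=U^\pm$. The ring $\tilde U/(I^+,I^-)$ is spanned by the groups $U^-\otimes U^+\otimes\Z[A]1_\nu$. These act faithfully on the rational vectors $\bv$, by Lemma~\ref{lstab} and \eqref{etri}. Hence this ring is $\dot U$, with the asserted decomposition. By (S), its finite modules are the objects of $\bC(\kk)$.
\end{proof}

When $I$ has one element, (G) is Proposition~\ref{pint}(b), and (S) follows from the faithfulness in Proposition~\ref{pint}(c). Thus \emph{Theorem~\ref{tmain} holds for each $L_i$}. We use this to prove (G) and (S) in general.

\subsection{Generation}

\begin{Proposition}
Assertion \textup{(G)} holds.
\end{Proposition}

\begin{proof}
Since the weight spaces are finitely generated, we may take $\kk$ to be a finite prime field. Let $x=(\lambda,r)$ be positive. Let $\xi\ne0$ be a covector on $W_x$, of weight $\nu$, which vanishes on $U^-_{i,n}W_x$ for all $i$ and all $n>0$. We must show that $\nu=\lambda$.

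Fix $i$, and consider the part of $\Ch_i(W_x)$ on the component of $t^\nu$. Take the $\dot U_i$-submodule generated by the weights above $\nu$. By Proposition~\ref{pint}(c), $\xi$ vanishes on it. By the theorem for $L_i$, it is a subobject. The quotient has highest weight $\nu$. Hence $\la a_i,\nu\ra\ge0$, and the quotient is supported on $\overline{\Gr}{}^\nu_{L_i}$.

Let $\pi_i:S^\nu\to\Gr_{L_i}$ be the limit map. We have shown that $\xi$ vanishes on the classes in \eqref{estd} supported in the open set where $\pi_i\notin\overline{\Gr}{}^\nu_{L_i}$. By the Mayer-Vietoris sequence in top degree, it vanishes on the classes supported in the union of these open sets. Since $\xi\ne0$, the complement
$$Y=\{g\in S^\nu\cap\Gr^\lambda\mid\pi_i(g)\in\overline{\Gr}{}^\nu_{L_i}\text{ for all }i\}$$
has real dimension $\la\rho,\lambda+\nu\ra$.

The set $Y$ is totally real, and the variety $S_\C^\nu\cap\Gr^\lambda_\C$ has pure complex dimension $\la\rho,\lambda+\nu\ra$ \cite[Theorem 3.2]{MV}. So the Zariski closure of $Y$ in this variety contains an irreducible component. Each $\pi_i$ maps that component into $\overline{\Gr}{}^\nu_{L_i,\C}$.

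We now use the complex equivalence with complex coefficients. Integration over the component is a non-zero covector of weight $\nu$ on the irreducible $\check G$-module of highest weight $\lambda$. Hyperbolic localization corresponds to restriction to the dual Levi subgroup $\check L_i$ \cite{BG}. Our covector factors through restriction to the closed set $\overline{\Gr}{}^\nu_{L_i,\C}$, and so through an $\check L_i$-quotient whose weights are all at most $\nu$. Hence it vanishes on the images of the simple lowering operators of $\check L_i$. Every simple root of $\check G$ belongs to some $\check L_i$. Therefore $\nu=\lambda$.

For $W_y(\kk[A])$, use raising operators and the weights below $\nu$. The quotient then has lowest weight $\nu$, so it is again supported on $\overline{\Gr}{}^\nu_{L_i}$, now with $\la a_i,\nu\ra\le0$. The resulting complex covector vanishes on the images of the simple raising operators, so $\nu$ is the lowest weight.
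\end{proof}

\subsection{Serre relations}

\begin{Lemma}\label{llef}
Let $V$ be a unital $\dot U_i\otimes\kk$-module, finitely generated over $\kk$. Let $u$ be a $\kk$-linear endomorphism of $V$ which commutes with $U_i^-$ and is homogeneous of weight $\eta$, with $c=\la a_i,\eta\ra>0$. Then $u=0$.
\end{Lemma}

\begin{proof}
Grade by $\la a_i,\cdot\ra$. By the theorem for $L_i$, every subquotient of $V$ is the character of a sheaf. So its largest and smallest degrees are opposite.

Suppose $uV\ne0$, and let $n_+$ and $n_-$ be its largest and smallest degrees. Since $uV$ is stable under $U_i^-$, the submodule it generates is $U_i^+\Z[A]uV$. This has smallest degree $n_-$ and largest degree at least $n_+$. Thus $n_++n_-\le0$.

The submodule generated by $V_{>n_+-c}$ is $U_i^-V_{>n_+-c}$, which is killed by $u$. The quotient by it has degrees at most $n_+-c$, and is non-zero in degree $n_--c$. Thus $n_++n_-\ge2c$, a contradiction.
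\end{proof}

\begin{Proposition}
Assertion \textup{(S)} holds.
\end{Proposition}

\begin{proof}
Let $V\in\bC(\kk)$. Suppose that $u\in I^+$ is homogeneous and does not kill $V$, and that its height is least possible. Its weight $\eta$ is a non-zero sum of the $\beta_i$, so $\la a_i,\eta\ra>0$ for some $i$. For $u^-\in U_i^-$, Proposition~\ref{pint}(c) and \eqref{r5} give an identity in $\tilde U$,
$$u^-u1_\nu=uu^-1_\nu+\textstyle\sum_{g,\tau}u_{g,\tau}\,g\,\tau1_\nu.$$
Here $g$ runs through the basis of $U_i^-$, and each $u_{g,\tau}\in\tilde U^+$ has smaller height than $u$.

We claim that every $u_{g,\tau}$ lies in $I^+$. If not, let $n$ be the largest degree of an element $g$ for which this fails. Apply the identity to $\bv$ over $\Q$, with $x$ deep. The terms involving $u$ vanish. By \eqref{etri}, the part whose first factor has weight $x-n(\beta_i,m_i)$ is
$$\textstyle\sum_{\deg g=n}\sum_\tau gv_x\otimes u_{g,\tau}\tau v_y=0.$$
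The vectors $gv_x$ are linearly independent, by Lemma~\ref{lface} and Proposition~\ref{pint}(b). Lemma~\ref{lstab} then shows that these $u_{g,\tau}$ lie in $I^+$. This proves the claim.

By minimality, the $u_{g,\tau}$ kill $V$. Hence $u$ commutes with $U_i^-$ on $V$, contrary to Lemma~\ref{llef}. The proof for $I^-$ is the same with the signs exchanged, using $W_x(\Q[A])\odot W_y(\Q)$.
\end{proof}

By Proposition~\ref{pcrit}, this completes the proof of Theorem~\ref{tmain}.

\section{The associated subgroups}\label{ssub}

\subsection{A Frobenius functor}\label{ssfrob}

A split reductive group scheme is generated, as an fppf sheaf, by its maximal torus and the root subgroups of the simple roots and their negatives. Hence a graded $\kk$-submodule of a representation is a subrepresentation if it is stable under the divided powers of these root vectors. In particular, a stable graded lattice in a rational representation is a representation over $\Z$; compare \cite[II.1.20, II.8.3]{Jan}.

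Given a representation of $\check H_\kk$, place its weight $\lambda$ in weight $(\lambda,\la\rho,\lambda\ra)$. The second entry is an integer by \cite[Lemma 3.9.1]{Nad}. Let $A$ act trivially. In Table~\ref{tab}, discard all terms involving $E_j$ or $F_j$, and let $e^{(l)},f^{(l)}$ act as the divided powers for $\check H$.

For $\lambda\in\sigma(\Lambda_T)$ we have $H_j(\lambda,r,1)=0$. So with $E_j=F_j=0$, the relations \eqref{r1}--\eqref{r4} reduce to $[e,f]=a/\epsilon$. Thus our rule is a homomorphism over $\Q$ which takes $\dot U_i$ into the Kostant form. It defines a monoidal functor
\begin{equation}\label{efrob}
\Rep(\check H_\kk)\to\bC(\kk)\simeq\bP(\kk)
\end{equation}
with values in $\bP^0(\kk)$. By the first paragraph, it is fully faithful, and its image is closed under subquotients.

\subsection{Relation to specialization}

We prove Theorem~\ref{tnadler}. The proof of \cite[Theorem 8.8.1]{Nad} uses only hyperbolic localization, base change, and the decomposition \cite[Theorem 3.6]{MV}. It is therefore valid over $\kk$. For $V\in\Rep(\check G_\kk)$, it gives a natural isomorphism, compatible with extension of scalars,
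\begin{equation}\label{espec}
\Ch(\pR V)_{(\nu,r)}\simeq\bigoplus_{\sigma(\mu)=\nu,\ \la2\rho_\C,\mu\ra=r}V_\mu.
\end{equation}
Here $2\rho_\C$ is the sum of the positive roots of $G_\C$. The group $A$ acts trivially, because on the complex side the action of $M$ extends to the connected group $M_\C$. Over $\C$, this isomorphism respects the monoidal structures defined by fusion \cite[Proposition 8.10.1]{Nad}.

\begin{Lemma}
There is a homomorphism $\iota:\check H\to\check G$ over $\Z$, dual to $\sigma$ on maximal tori, with the following property. For every $\kk$, the sheaf $\pR V$, with its perverse degree forgotten, is the image of $\iota^*V$ under \eqref{efrob}.
\end{Lemma}

\begin{proof}
For $V$ irreducible over $\Q$, the degrees $r$ in \eqref{espec} all have the same parity. The operators $E_j,F_j$ change $r$ by an odd number, so they vanish. The remaining operators satisfy $[e_i,f_{i'}]=\delta_{ii'}a_i/\epsilon_i$. Since $V$ is finite-dimensional, they also satisfy the Serre relations. Thus every rational representation of $\check G$ is naturally a representation of $\check H_\Q$.

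A $\check G$-stable lattice is stable under the $\dot U_i$, by \eqref{espec} over $\Z$. It is therefore a representation of $\check H$. Applying this to the finitely generated subrepresentations of $\Z[\check G]$ gives a coalgebra homomorphism $\Z[\check G]\to\Z[\check H]$. It is a ring homomorphism because it is so over $\C$. This defines $\iota$.

A general $V\in\Rep(\check G_\kk)$ is a quotient of $V'\otimes\kk$ for a lattice $V'$ \cite[Proposition 3]{Ser}. The last assertion follows by naturality.
\end{proof}

For general reductive group schemes, a homomorphism which is generically an embedding need not be one at the prime two; see \cite{PY}. The next proof shows that this does not happen here.

\begin{Lemma}
The homomorphism $\iota$ is a closed embedding.
\end{Lemma}

\begin{proof}
We first show that $d\iota(e_i)$ is not divisible by any prime $\ell$. The elements $d\iota(e_i)$ and $d\iota(f_i)$ have non-zero weight, so they are integral combinations of root vectors of $\check G$. Their bracket is the character $(\alpha+\theta\alpha)/\epsilon_i$ of $T_\C$, where $\alpha$ is any root of $G_\C$ restricting to $a_i$. If $\ell$ divided $d\iota(e_i)$, this character would be divisible by $\ell$ in the root lattice of $G_\C$.

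The involution $\theta$ permutes the roots restricting to $a_i$, and fixes at most one of them. Their number has the parity of $m_i$. If $m_i$ is odd, we may take $\alpha=\theta\alpha$. The character is then the root $\alpha$, which is indivisible in the root lattice.

If $m_i$ is even, no such root is fixed. Suppose $\alpha+\theta\alpha=\ell\alpha'$ with $\alpha'$ in the root lattice. Restricting to $S$ shows that $\ell=2$. Since $\alpha$ is indivisible, $\alpha$ and $\theta\alpha$ lie in the same simple factor, and $0<|\alpha'|<|\alpha|$. In an irreducible root system, a non-zero element of the root lattice which is shorter than the long roots is a root. Thus $\alpha'$ is a $\theta$-fixed root restricting to $a_i$, a contradiction.

Now consider the kernel of $\iota$ on a geometric fiber. It meets the maximal torus trivially. Its Lie algebra is stable under the normalizer of the torus, and contains neither the zero weight nor a simple root. Hence it is zero. The kernel is then \'etale and normal, so central, and so trivial. Therefore $\iota$ is a monomorphism. A monomorphism from a reductive group scheme to a separated group scheme of finite presentation is a closed embedding \cite[Theorem 5.3.5]{Con}.
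\end{proof}

By Section~\ref{ssfrob} and the first lemma, $\bQ(\kk)$ is contained in the image of \eqref{efrob}. Conversely, a representation $V$ of $\check H_\kk$ embeds in $V\otimes\Z[\check H]$, with the action on the second factor. By the second lemma, this is a quotient of $V\otimes\Z[\check G]$. By local finiteness, $V$ is a subquotient of the restriction of an object of $\Rep(\check G_\kk)$. This proves Theorem~\ref{tnadler}.

\subsection{Even multiplicities and characteristic two}

We prove Theorem~\ref{ttwo}. If every $m_i$ is even, then $\la\rho,\cdot\ra$ is integral on $\Lambda$, every $J$ is empty, and $A$ commutes with all of the operators. Regard the complex group dual to $\check G'$ as a real group. It has the same $\Lambda,a_i,\beta_i$, with all $m_i=2$ and trivial component group. By Theorem~\ref{tmain} for both groups, $\bP^0(\kk)$ is the category of objects with an action of $A$ in the Satake category of this complex group. Part (a) now follows from \cite{MV}.

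For (b), take a representation of $\check G'_\kk$, graded by $X$ as in Section~\ref{ssfrob}. Let $A$ act trivially. Let \emph{every} basis element of $U^\pm_{i,n}$ in Table~\ref{tab} act as the $n$-th divided power of the corresponding root vector of $\check G'$. We claim that this defines an action of $\dot U_i$. For $m_i$ even this is clear, so let $m_i$ be odd.

The dual basis elements of degree $n$ in $\cN^\pm$ sum to $p^{\pm n}$, and conjugation by $c_\gamma$ or $c'_\gamma$ changes $p$ only by a sign. So by Lemma~\ref{ltheta}, our rule is compatible with tensor products in characteristic two. Every representation of the $i$-th Levi subgroup of $\check G'_\kk$ is a quotient of a sum of tensor products of two Weyl modules with regular highest weights \cite[Sections 23.3, 31.2]{Lus}. It therefore suffices to treat such a Weyl module.

Take the standard object $W_y(\Z)$ of $L_i$. Since the character of $A$ is trivial, its last covector is $\pm p^dc_y$. The span of the covectors $c_yp^N$, for $0\le N\le d$, is saturated. By Section~\ref{ssop}, it is stable under the transposed operators, and it is killed by $E_2^t$ and $F_2^t$ when these are present. So its dual is a $\dot U_i$-module. For $n=2l+k$ with $k\in\{0,1\}$, the transpose of each basis element of $U^+_{i,n}$ takes $c_yp^N$ to $c_yp^{N-n}$ times
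$$\binom{\lfloor N/2\rfloor}{l}\binom{N\bmod2}{k}\equiv\binom Nn\pmod2.$$
Symmetrically, $U^-_{i,n}$ gives the coefficient $\binom{d-N}{n}$ modulo two. Thus the reduction of this module modulo two is the Weyl module, with the action prescribed by our rule. This proves the claim.

Relation \eqref{r5} holds in $\check G'$. We obtain a monoidal functor $\Rep(\check G'_\kk)\to\bP^0(\kk)$ which preserves characters. As in Section~\ref{ssfrob}, it is fully faithful, and its image is closed under subquotients. So the simple module of highest weight $\lambda$ goes to a simple object with support $\overline{\Gr}{}^\lambda$. The component group of the stabilizer of $t^\lambda$ is a quotient of the $2$-group $A$. Hence $\mathrm{IC}^\lambda$ is the only such simple object. This proves Theorem~\ref{ttwo}.

\end{document}
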